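\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,mathtools,hyperref}
\usepackage[margin=1.1in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Fs}{\mathscr F}
\newcommand{\Gs}{\mathscr G}
\newcommand{\bR}{\mathbf R}
\newcommand{\qq}{\mathfrak q}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Ut}{\tilde U}
\newcommand{\Zt}{\tilde Z}
\newcommand{\ta}{\tilde\tau}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

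\title[Brownian motion of shocks in an anharmonic chain]{Brownian motion of shocks in an anharmonic chain by a microscopic $a$-contraction with shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a weak shock in a chain of anharmonic oscillators with conservative noise of intensity $\s$, whose Euler equation is the isothermal $p$-system.
We first prove that a weighted relative entropy of the law of the chain contracts up to a random shift, with a thermal error of order $1/\s$ per unit time.
This holds for each fixed large $\s$, for all times, and for every perturbation of finite entropy. In particular, the shock stays microscopically sharp.
We then determine the fluctuations at the Euler scale $N$, in the whole regime $\sqrt N\ll\s\ll N$ of Fritz and Marchesani--Olla.
The shock performs a Brownian motion with an explicit diffusion constant, and the fluctuation fields solve the $p$-system linearized across the shock.
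\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We consider an infinite chain of oscillators in contact with conservative heat baths at unit temperature. The stretches $r_i$ and the momenta $p_i$, $i\in\ZZ$, solve
\begin{equation}\label{chain}
\left\{
\begin{aligned}
dr_i&=(p_{i+1}-p_i)\,dt+\s\Delta V'(r)_i\,dt+\sqrt{2\s}\,(dB^r_{i-1}-dB^r_i),\\dp_i&=(V'(r_i)-V'(r_{i-1}))\,dt+\s\Delta p_i\,dt+\sqrt{2\s}\,(dB^p_{i-1}-dB^p_i).
\end{aligned}\right.
\end{equation}
Here $\Delta$ is the discrete Laplacian, the $B_i=(B_i^r,B_i^p)$ are independent planar Brownian motions, and $V\in C^2(\RR)$ satisfies $0<\inf V''\le\sup V''<\infty$. The drift is Lipschitz, so \eqref{chain} is well posed in exponentially weighted $\ell^2$ spaces. We write
\[
u_i=(r_i,p_i),\qquad z_i=(V'(r_i),p_i),
\]
and we denote the components of a vector $W\in\RR^2$ by $W^r,W^p$.

The equilibrium states are products of the probability measures
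\[
\pi_Z(du)\propto\exp\big(Z\cdot u-V(r)-p^2/2\big)\,du,\qquad Z\in\RR^2 .
\]
Under $\pi_Z$, the mean of $z$ is $Z$, and the mean of $u$ has the form $\bR(Z)=(R(Z^r),Z^p)$. The function $R$ is smooth, and $1/\sup V''\le R'\le1/\inf V''$. Its inverse $\tau$ is the tension. On space and time scales $N\gg\s$, the chain should be described by the isothermal $p$-system
\begin{equation}\label{Euler}
r_t-p_x=0,\qquad p_t-\tau(r)_x=0 .
\end{equation}

For smooth solutions, Euler limits of this kind follow from the relative entropy method of Yau \cite{Yau}; see \cite{OVY,EO}. In the presence of shocks, the chain \eqref{chain} was studied by Fritz \cite{Fritz11} and by Marchesani--Olla \cite{MO18,MO19}, with a noise intensity $\s=\s_N$ in the regime
\begin{equation}\label{regime}
\s_N/N\to0,\qquad N/\s_N^2\to0 .
\end{equation}
They showed by stochastic compensated compactness (see also \cite{FT}) that all limit points are weak solutions of \eqref{Euler}. That argument does not identify the limit and gives no rate, so it does not reach the fluctuations. Euler-scale fluctuations of a chain in equilibrium were obtained by Olla--Xu \cite{OX}. The nonequilibrium theories of Chang--Yau \cite{CY} and Jara--Menezes \cite{JM} concern smooth profiles in the diffusive scaling.

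Two classical questions about a shock in a particle system are whether it remains sharp on the microscopic scale, and how its position fluctuates (see \cite{Spohn}). For the asymmetric exclusion process, Ferrari--Kipnis--Saada \cite{FKS} proved that the shock is sharp. Ferrari--Fontes \cite{FF} proved that its displacement is Gaussian and is determined by the initial configuration. General profiles were treated in \cite{Rez,Sep}. These proofs use the order-preserving structure of a model with one conservation law. With two conservation laws, exact shock measures are known for special exclusion dynamics \cite{RS}. Shocks in anharmonic chains have been studied by molecular dynamics \cite{MS}, but we know of no rigorous answer to either question for a chain. We answer both for weak shocks of \eqref{chain}.

Our tool comes from the theory of inviscid limits. In the method of $a$-contraction with shifts of Kang--Vasseur \cite{KV21,KVInv}, the relative entropy with respect to a viscous shock is given a monotone weight, and the shock is moved by a feedback law. The resulting functional decreases for perturbations of any size. Eo--Eun--Kang--Oh \cite{EEKO} developed this for the isothermal Navier--Stokes system, and their argument is the model for ours. Deterministic limits to more general solutions with shocks were obtained in \cite{CKV} from the Navier--Stokes system and in \cite{CKK} from the Boltzmann equation. Here we apply the method to the law of the particle system itself.

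\subsection{Fluctuations of a shock}
Fix $U_-=(r_-,p_-)$ with $\tau''(r_-)>0$, and put $\tau_-=\tau(r_-)$. For small $\e>0$, define
\[
\tau_+=\tau_--\e,\qquad r_+=R(\tau_+),\qquad s=\sqrt{\e/(r_--r_+)},\qquad p_+=p_-+\e/s .
\]
Then $U_-$ and $U_+=(r_+,p_+)$ are joined by a $2$-shock of \eqref{Euler} with speed $s$. The sound speeds $c_\pm=\sqrt{\tau'(r_\pm)}$ satisfy $c_+<s<c_-$. We set $J=U_--U_+$ and $Z_\pm=(\tau_\pm,p_\pm)$. The case $\tau''(r_-)<0$ and the case of $1$-shocks follow by symmetry.

Let $A(W^r,W^p)=(W^p,W^r)$. Lemma \ref{lem-profile} provides a viscous shock $\Ut=\bR(\Zt)$, with $\Zt=(\ta,\tilde p)$, such that
\begin{equation}\label{profile}
-s\Ut'=A\Zt'+\Zt'',\qquad \Ut(\pm\infty)=U_\pm .
\end{equation}
The local Gibbs state of a shock located at $X\in\RR$ is
\[
\Pi_X=\bigotimes_{i\in\ZZ}\pi_{\Zt((i-X)/\s)} .
\]
Theorem \ref{thm-contr} below gives a microscopic position $X(t)$ of the shock. The rescaled position and the fluctuation field are
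\[
\Xcal^N(t)=\frac{X(Nt)-sNt}{\sqrt N},\qquad
\Phi^N_t(f)=\frac1{\sqrt N}\sum_i f\Big(\frac iN\Big)\cdot\Big(u_i(Nt)-\Ut\Big(\frac{i-sNt}{\s}\Big)\Big).
\]

The linearization of \eqref{Euler} at a shock involves both a perturbation of the states and a displacement of the front (see \cite{BM}). We use it in dual form. Given $T>0$, $f\in C_c^\infty(\RR;\RR^2)$ and $\theta\in C^\infty([0,T])$, let $\psi$ be the Lipschitz solution on $[0,T]\times\RR$ of
\begin{equation}\label{dual}
\left\{
\begin{aligned}
&\psi^r_t=c_\pm^2\psi^p_x,\quad \psi^p_t=\psi^r_x\qquad\text{for }\pm(x-st)>0,\\
&\psi(T,\cdot)=f,\qquad J\cdot\psi(t,st)=\Lambda(t)\coloneqq J\cdot f(sT)+\int_t^T\theta .
\end{aligned}\right.
\end{equation}
It is constructed explicitly in Section \ref{sec-dual}.

To describe the limit, let $\Phi_0$ be the centered Gaussian white noise with
\[
\EE\,\Phi_0(f)^2=\sum_\pm\int_{\pm x>0}\big(c_\pm^{-2}(f^r)^2+(f^p)^2\big)\,dx .
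\]
Put $l(c)=(c,-1)$ and
\[
\Gamma_t=\frac{s^2}{\e(c_-+s)}\Big[l(c_-)\mathbf 1_{((s-c_-)t,\,0)}
+\frac{c_++c_-}{2c_+}\,l(c_+)\mathbf 1_{(0,\,(s-c_+)t)}
+\frac{c_+-c_-}{2c_+}\,l(-c_+)\mathbf 1_{(0,\,(s+c_+)t)}\Big].
\]

\begin{theorem}\label{thm-clt}
There is $\e_0>0$, and for each $\e\in(0,\e_0)$ there is $\s_0$, such that the following holds for the chain \eqref{chain} started from $\Pi_0$.

\noindent (i) For $T,f,\theta,\psi$ as in \eqref{dual}, there is $C$ such that, whenever $\s_0\le\s\le N$,
\begin{equation}\label{clt-est}
\EE\Big|\Phi^N_T(f)+\int_0^T\theta\,\Xcal^N dt-\Phi_0^N(\psi(0,\cdot))\Big|
\le C\bigg(\Big(\frac\s N\Big)^{1/4}+\frac{\sqrt N}{\s}\bigg).
\end{equation}
(ii) Assume \eqref{regime}. Then any finite family of the variables $\Phi^N_t(f)$ and $\int_0^T\theta\,\Xcal^Ndt$ converges in law to the corresponding family of variables $\Phi_t(f)$ and $\int_0^T\theta\,\Xcal\,dt$. Here $\Xcal(t)=\Phi_0(\Gamma_t)$ is a Brownian motion with variance $\mathsf Dt$,
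\begin{equation}\label{diffusion}
\mathsf D=\frac{2s^4}{\e^2(c_-+s)^2}\bigg[c_--s+\frac{(s-c_+)(c_-+c_+)^2+(s+c_+)(c_--c_+)^2}{4c_+^2}\bigg],
\end{equation}
and
\[
\Phi_t=\Phi_t^{reg}+\Xcal(t)\,J\,\delta_{st}.
\]
The field $\Phi_t^{reg}$ is the linear image \eqref{reg} of $\Phi_0$, and $\EE\,\Phi_t^{reg}(f)^2\le C\|f\|_{L^2}^2$.
\end{theorem}

\begin{remark}\label{rem-clt}
(1) The three terms of $\Gamma_t$ are the three families of sound waves that enter the shock before time $t$. As in \cite{FF}, the noise of the dynamics does not contribute to the limit.

(2) The fourth family leaves the shock, which has no analogue for one conservation law. If $f=\phi\,l(-c_-)$ with $\phi$ supported in the wake $(-c_-t,st)$, then the variance of $\Phi_t(f)$ is its equilibrium value $2\|\phi\|_{L^2}^2$ multiplied by
\begin{equation}\label{wake}
\frac{(c_--s)^3+(c_-/c_+)^2\big((s-c_+)^3+(s+c_+)^3\big)}{(c_-+s)^3}=1+\frac{c_--c_+}{2s}+O(\e^2).
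\end{equation}
Thus the wake is noisier than the Gibbs state with the same stretch and momentum.

(3) The convergence of $\Xcal^N$ is tested against smooth functions of time. The fields converge at fixed times, and they locate the shock at those times. Indeed, if $f$ is bounded, supported within distance $\delta$ of $st$, and $J\cdot f(st)=1$, then $\Phi_t(f)=\Xcal(t)+O(\sqrt\delta)$ in $L^2$.

(4) We do not treat strong shocks, nor the central limit theorem for $\s\lesssim\sqrt N$.
\end{remark}

\subsection{Contraction property for a fixed noise}
Theorem \ref{thm-clt} requires a relative entropy of size $o(\sqrt N)$ at times of order $N$, whereas a law of large numbers requires only $o(N)$. The next theorem provides this bound. It involves no scaling limit. We write $H(\cdot|\cdot)$ for the relative entropy of probability measures.

\begin{theorem}\label{thm-contr}
There is $\e_0>0$, and for each $\e\in(0,\e_0)$ there are $\s_0$ and $C$, such that the following holds for $\s\ge\s_0$. Let the initial law $\mu_0$ of \eqref{chain} satisfy $H(\mu_0|\Pi_0)<\infty$. Then there is a shift $X(t)$, determined by the trajectory up to time $t$, with $X(0)=0$ and $|\dot X|\le C$, such that for all $t\ge0$
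\begin{equation}\label{contr}
\EE H\big(\mu_t^X\big|\Pi_{X(t)}\big)+\EE\int_0^t|\dot X-s|^2\,dt'\le C\Big(H(\mu_0|\Pi_0)+1+\frac t\s\Big).
\end{equation}
Here $\mu^X_t$ is the conditional law of $u(t)$ given the path of $X$ on $[0,t]$. Moreover, for each $\phi\in C_c(\RR)$,
\begin{equation}\label{sharp}
\limsup_{t\to\infty}\frac1t\,\EE\int_0^t\Big|\frac1\s\sum_i\phi\Big(\frac{i-X}{\s}\Big)\Big(u_i-\Ut\Big(\frac{i-X}\s\Big)\Big)\Big|^2dt'\le\frac{C_\phi}{\s}.
\end{equation}
\end{theorem}

\begin{remark}
The right-hand side of \eqref{sharp} has the order of the thermal variance of an average over $\s$ sites. So for a fixed dynamics, and after a perturbation of any finite entropy, the shock keeps its width and its shape in the long-time average, up to fluctuations of thermal size.
\end{remark}

The weight, the feedback law for the shift, and the reduction to a nonlinear Poincar\'e inequality are taken from \cite{KV21,EEKO}. A quadratic control of $\dot X-s$ appears in \cite{KVW,CKV}. Localizing the entropy by means of marginals is also an old device \cite{Fritz90,Var}, and the passage from a sharp entropy bound to fluctuations follows the strategy of \cite{JM}.

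Two further ideas are needed. First, the weight produces an entropy flux, and the contraction needs its exact leading term. We express this flux through the conditional mean of $z_i$ given the sites to its right, and compare that mean with block averages by a martingale identity. Second, the shift must react to the configuration, and conditioning on it raises the entropy. We observe the chain only at intervals of order $\s$ and only to thermal accuracy. The cost then has the same order as the thermal error.

\section{Proof of Theorem \ref{thm-contr}: Contraction Property}\label{sec-contr}

Constants never depend on $\s$, $N$, the microscopic time or the initial law. In Lemma \ref{lem-profile}, Section \ref{sec-rel} and Section \ref{sec-exp} they are also independent of $\e$.

\subsection{Preliminaries}

\subsubsection{Small viscous shocks}
Put $\gamma=-R''(\tau_-)>0$.

\begin{lemma}\label{lem-profile}
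For small $\e$, \eqref{profile} has a solution such that $y=(\tau_--\ta)/\e$ increases from $0$ to $1$, $y(0)=1/2$, and
\begin{gather}
(1+s^{-2})\,y'=\frac{s\gamma\e}2\,y(1-y)(1+O(\e)),\qquad \tilde p'=-\frac{\ta'}{s}(1+O(\e)),\label{jacobian}\\
|y''|+|\Zt''|+|\Zt'''|\le Cy'.\label{derivs}
\end{gather}
\end{lemma}

\begin{proof}
The function $Q(\tau)=\tau-\tau_--s^2(R(\tau)-r_-)$ vanishes at $\tau_\pm$, and $Q''=s^2\gamma+O(\e)$ in between. Hence $Q'=O(\e)$ and $Q=-\frac12s^2\gamma\e^2y(1-y)(1+O(\e))$ there. Consider the system
\[
s\ta'=(1-\kappa)Q(\ta),\qquad s\kappa'=(1-\kappa)(1-\kappa Q'(\ta))-s^2\kappa .
\]
For a large $C$, the rectangle $[\tau_+,\tau_-]\times\{|\kappa-(1+s^2)^{-1}|\le C\e\}$ is forward invariant. Take orbits starting closer and closer to $\tau_-$, translated so that $y(0)=1/2$. A subsequence converges to an entire orbit in the rectangle, along which $\ta$ decreases from $\tau_-$ to $\tau_+$.

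The function $P=-\kappa Q(\ta)$ satisfies $s\ta'=Q+P$ and $P'=-sP-\ta'$. Set $\tilde p=p_--(P+\ta-\tau_-)/s$. Then $\tilde p'=P$ and $-s(\Ut-U_-)=A(\Zt-Z_-)+\Zt'$, which gives \eqref{profile}. The bound on $\kappa$ gives \eqref{jacobian}. Each derivative of $\ta$ or $\tilde p$ is $Q(\ta)$ times a bounded function, and $|Q|\le C\e y'$. This gives \eqref{derivs}.
\end{proof}

For a position $X$, we write $\xi_i=(i-X)/\s$, $\Zt_i=\Zt(\xi_i)$, $\Ut_i=\Ut(\xi_i)$, and
\[
v_i=u_i-\Ut_i,\qquad w_i=z_i-\Zt_i,\qquad \omega_i=y'(\xi_i)/\s .
\]
By \eqref{derivs},
\begin{equation}\label{omega}
\sum_i\omega_i\le C,\qquad \omega_i\le\frac C\s,\qquad |\omega_{i+j}-\omega_i|\le C\frac{|j|}\s\,\omega_i\quad\text{for }|j|\le10\s .
\end{equation}
Let $(\Acal w)_i=(w^p_{i+1}-w^p_i,\ w^r_i-w^r_{i-1})$. If $\dot X=s+q$, then \eqref{chain} becomes
\begin{equation}\label{eq-v}
dv_i=\Big((\Acal w)_i+\s\Delta w_i+\frac q\s\,\Ut'(\xi_i)+\rho_i\Big)dt+\sqrt{2\s}\,(dB_{i-1}-dB_i),
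\end{equation}
where $\rho_i=(\Acal\Zt)_i+\s\Delta\Zt_i+\frac s\s\Ut'(\xi_i)$. By \eqref{profile} and \eqref{derivs}, $|\rho_i|\le C\omega_i/\s$.

\subsubsection{Relative quantities}\label{sec-rel}
For $W\in\RR^2$, with the profile evaluated at $\xi$, define
\begin{gather*}
\Ucal_\xi(W)=\bR(\Zt+W)-\bR(\Zt),\qquad
R_\xi(W)=R(\ta+W^r)-R(\ta)-R'(\ta)W^r,\\
\eta_\xi(W)=H(\pi_{\Zt+W}|\pi_{\Zt})=\tfrac12(W^p)^2+\int_0^{W^r}tR'(\ta+t)\,dt .
\end{gather*}
The map $\Ucal_\xi$ is a bi-Lipschitz bijection of $\RR^2$. For all $W$,
\begin{equation}\label{rel}
\begin{gathered}
c|W|^2\le\eta_\xi\le C|W|^2,\qquad |R_\xi|+|\partial_{\ta}\eta_\xi|+|\partial_{\ta}R_\xi|\le C|W|^2,\\
|\nabla_W\eta_\xi|+|\nabla_WR_\xi|+|\partial_{\ta}\,\Ucal_\xi|\le C|W|.
\end{gathered}
\end{equation}
These follow from Taylor's formula if $|W^r|\le1$, and from the bounds on $R'$ otherwise.

The measures $\pi_Z$ are uniformly log-concave. Hence they satisfy the logarithmic Sobolev and Talagrand inequalities, uniformly in $Z$ (see \cite{BGL}): for every probability measure $\varpi$ on $\RR^2$,
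\begin{equation}\label{LSI}
c\,\mathsf W_2(\varpi,\pi_Z)^2\le H(\varpi|\pi_Z)\le C\int\Big|\nabla\log\frac{d\varpi}{d\pi_Z}\Big|^2d\varpi ,
\end{equation}
where $\mathsf W_2$ is the quadratic Wasserstein distance. Since $z$ is a Lipschitz function of $u$, the first inequality gives
\begin{equation}\label{T2}
\begin{gathered}
\Big|\int u\,d\varpi-\bR(Z)\Big|^2+\Big|\int z\,d\varpi-Z\Big|^2\le CH(\varpi|\pi_Z),\\
\operatorname{Var}_\varpi u+\operatorname{Var}_\varpi z\le C\big(1+H(\varpi|\pi_Z)\big).
\end{gathered}
\end{equation}

\subsubsection{Conditional entropies and dissipation}
Let $\mu$ be a law on configurations with $H\coloneqq H(\mu|\Pi_X)<\infty$. We write $E$ for the expectation under $\mu$, and for the chain started from $\mu$. In the applications $\mu$ is a conditional law, and $\EE$ is the full expectation.

Let $\Fs_i$ be generated by $(u_j)_{j\ge i}$, and let $H_i$ be the relative entropy of the restrictions of $\mu$ and $\Pi_X$ to $\Fs_i$. Let $\mu_i$ be the conditional law of $u_i$ given $\Fs_{i+1}$. Define
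\[
e_i=H_i-H_{i+1}=E\,H(\mu_i|\pi_{\Zt_i}),\qquad M_i=E[w_i|\Fs_{i+1}],\qquad m_i^2=E|M_i|^2 .
\]
The tail field of $\Pi_X$ is trivial, so $H=\sum_ie_i$. By \eqref{T2}, $m_i^2\le Ce_i$.

The variables $w_i-M_i$ are orthogonal martingale differences, with variance at most $C(1+e_i)$. The same holds for $v_i-E[v_i|\Fs_{i+1}]$. Hence, for deterministic, finitely supported $b$,
\begin{equation}\label{linear}
\Big\|\sum_ib_i\cdot v_i\Big\|_{L^2(\mu)}+\Big\|\sum_ib_i\cdot w_i\Big\|_{L^2(\mu)}\le C\Big(\sum_i|b_i|^2\Big)^{1/2}+C\sum_i|b_i|\sqrt{e_i}.
\end{equation}

Define $d_i\in L^2(\mu;\RR^2)$ by
\begin{equation}\label{def-d}
E[d_iF]=E\big[(w_{i+1}-w_i)F-(\nabla_{u_{i+1}}-\nabla_{u_i})F\big]
\end{equation}
for all $C^1_b$ functions $F$ of finitely many sites. By truncation, the identity extends to Lipschitz $C^1$ functions of finitely many sites. The two good terms are
\[
\Ecal=\sum_i\omega_ie_i,\qquad \Dcal=\s\sum_iE|d_i|^2,
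\]
with $\Dcal=\infty$ if some $d_i$ does not exist.

\subsection{The weight and the shift functional}
Let $\iota>0$ be a small constant, fixed in Lemma \ref{lem-contr}. We set
\[
\lambda=\e/\iota,\qquad a(\xi)=1+\lambda y(\xi),\qquad a_i=a(\xi_i).
\]
We assume $\e\le\iota^2$, so that $\e\le\lambda\le\iota\le1$. The weighted entropy is
\begin{equation}\label{def-H}
\Hcal=\sum_ia_ie_i=H+\sum_i(a_{i+1}-a_i)H_{i+1}.
\end{equation}
Thus $H\le\Hcal\le2H$.

For a function $W$ on $\RR$, put $\|W\|^2=\int|W|^2y'\,d\xi=\int_0^1|W|^2dy$. For $W\colon\RR\to\RR^2$, define
\begin{align*}
Y(W)&=\int\big(-a'\eta_\xi(W)+a\Zt'\cdot\Ucal_\xi(W)\big)\,d\xi,\\
B(W)&=-\int\big(a'(s\eta_\xi(W)+W^rW^p)+s\e a y'R_\xi(W)\big)\,d\xi .
\end{align*}
By \eqref{rel},
\begin{equation}\label{YB-lip}
\begin{aligned}
|Y(W)-Y(W')|&\le C(1+\|W\|+\|W'\|)\|W-W'\|,\\
|B(W)-B(W')|&\le C(\|W\|+\|W'\|)\|W-W'\|.
\end{aligned}
\end{equation}

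Let $K$ be the cubic B-spline. It is nonnegative, of class $C^2$, supported in $[-2,2]$, and its integer translates sum to one. Let $k\in(0,1)$ be a small constant, $\ell=\lceil k\s\rceil$, and $K_\ell(x)=K(x/\ell)/\ell$. Then $\sum_iK_\ell(x-i)=1$. We define the block averages
\[
\bar v(\xi)=\sum_iK_\ell(X+\s\xi-i)\,v_i,\qquad \bar w(\xi)=\sum_iK_\ell(X+\s\xi-i)\,w_i .
\]
The shift will be driven by
\[
\hat Y=Y(\hat w),\qquad\text{where }\ \hat w(\xi)=\Ucal_\xi^{-1}(\bar v(\xi)).
\]
Finally, for constants $c_0,q_*>0$, let
\[
\Psi(q,Y)=qY+c_0q^2-\min_{|q'|\le q_*}\big(q'Y+c_0q'^2\big)\qquad(|q|\le q_*).
\]
The minimizer $\qq(Y)$ is the projection of $-Y/(2c_0)$ onto $[-q_*,q_*]$, and
\begin{equation}\label{dPsi}
\partial_Y\Psi(q,Y)=q-\qq(Y).
\end{equation}

\subsection{Main proposition}
The function $\Psi$ is the cost of using the velocity $s+q$ in place of the optimal one. It is the only source of growth apart from the thermal error.

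\begin{proposition}\label{prop-main}
There are $\iota,\e_0>0$, and for each $\e\in(0,\e_0)$ there are positive constants $c_0,q_*,k,\s_0,c,C$, with the following property. Let $\s\ge\s_0$, and let $X(t)=X_0+(s+q)t$ be deterministic, with $|q|\le q_*$. For the chain started from any law of finite entropy relative to $\Pi_{X_0}$,
\begin{equation}\label{main-est}
\Hcal(t)+c\int_0^t(\Ecal+\Dcal+q^2)\,dt'\le\Hcal(0)+\int_0^tE\,\Psi(q,\hat Y(t'))\,dt'+\frac{Ct}\s .
\end{equation}
\end{proposition}

\subsection{Proof of Theorem \ref{thm-contr} from Proposition \ref{prop-main}}
Let $h=\vartheta\s$, with a small constant $\vartheta\in(0,1)$ chosen below. Put $t_j=jh$ and $\delta=q_*/\lceil\sqrt\s\,\rceil$. We define the shift by $X(0)=0$ and
\[
\dot X=s+q_j\quad\text{on }(t_j,t_{j+1}),\qquad q_j=\text{the point of $\delta\ZZ$ nearest to }\qq(\hat Y(t_j)),
\]
with a fixed rule for ties. Let $\Gs_j$ be the finite field generated by $q_0,\dots,q_j$. On $(t_j,t_{j+1}]$, the quantities $H,\Hcal,\Ecal,\Dcal$ refer to the conditional law given $\Gs_j$. By the Markov property, Proposition \ref{prop-main} applies on this interval, on each atom of $\Gs_j$.

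\smallskip\noindent\emph{Step 1: the cost of freezing the velocity.}
Write $q=q_j$ and $Y_j=\hat Y(t_j)$. We have $\Psi(q,Y_j)\le c_0\delta^2$. Indeed, $\Psi(q,Y_j)=c_0(q-\qq(Y_j))^2$ if the minimizer is interior, and $q=\qq(Y_j)$ otherwise. By \eqref{dPsi},
\[
\Psi(q,Y)\le C\delta^2+C\min\big(|Y-Y_j|,\,|Y-Y_j|^2\big).
\]
Let $\Sigma(t)=\|\bar v(t)-\bar v(t_j)\|$. Then \eqref{YB-lip} gives
\begin{equation}\label{freeze}
\Psi(q,\hat Y(t))\le\frac C\s+C\Sigma^2+C\Sigma\|\bar v(t)\|\le\frac C\s+\frac C\vartheta\Sigma^2+C\vartheta\|\bar v(t)\|^2 .
\end{equation}
By \eqref{linear} and \eqref{omega}, $E\|\bar v(t)\|^2\le C(\Ecal+1/\s)$.

To estimate $\Sigma$, we use \eqref{eq-v} and sum by parts. The drift of $\bar v(t,\xi)$ is a linear combination of the $v_i$ and $w_i$, plus a deterministic term $O(|q|/\s+\s^{-2})$. The coefficients are $O(\s^{-2})$, and they vanish unless $|X+\s\xi-i|\le2\ell+1$. By \eqref{linear} and \eqref{omega}, the expected squared norm of the drift is at most $C\s^{-2}(\Ecal+q^2+1/\s)$. The martingale part has variance at most $C\s\ell^{-3}h\le C/\s$. Hence
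\[
E\,\Sigma(t)^2\le\frac{Ch}{\s^2}\int_{t_j}^t(\Ecal+q^2)\,dt'+\frac C\s .
\]
Inserting this into \eqref{freeze}, we find for $t\le t_{j+1}$ that
\[
\int_{t_j}^tE\,\Psi(q,\hat Y)\,dt'\le C\vartheta\int_{t_j}^t(\Ecal+q^2)\,dt'+C .
\]
We fix $\vartheta$ so that $C\vartheta\le c/2$. The right-hand side of \eqref{main-est} is finite because second moments are bounded. So we may absorb the integral and obtain
\begin{equation}\label{step}
\Hcal(t)+\frac c2\int_{t_j}^t(\Ecal+\Dcal+q_j^2)\,dt'\le\Hcal(t_j+)+C,\qquad t_j<t\le t_{j+1}.
\end{equation}
Here $\Hcal(t_j+)$ is computed from the law of $u(t_j)$ given $\Gs_j$.

\smallskip\noindent\emph{Step 2: the cost of an observation.}
The position $X(t_j)$ is $\Gs_{j-1}$-measurable. When we condition also on $q_j$, each $H_i$ increases in mean by a conditional mutual information with $q_j$, and so does $H$. This is at most the Shannon entropy of $q_j$. Comparing the law of $q_j$ with a discrete Gaussian, we bound that entropy by
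\[
\frac{ch}8\,\EE q_j^2+\log\sum_{q\in\delta\ZZ}e^{-chq^2/8}\le\frac{ch}8\,\EE q_j^2+C,
\]
since $h\delta^2$ is bounded below. The coefficients in the second expression of \eqref{def-H} are nonnegative and sum to at most $2$. Thus
\begin{equation}\label{jump}
\EE\Hcal(t_j+)\le\EE\Hcal(t_j)+\frac{ch}4\,\EE q_j^2+C .
\end{equation}

\smallskip\noindent\emph{Step 3: summation.}
Adding \eqref{step} and \eqref{jump} over $j$, we get
\begin{equation}\label{full}
\EE H(t)+\EE\int_0^t\big(\Ecal+\Dcal+|\dot X-s|^2\big)\,dt'\le C\Big(H(\mu_0|\Pi_0)+1+\frac t\s\Big)
\end{equation}
at the times $t_j$. The estimate at $t_{j+1}$ bounds $h\,\EE q_j^2$. Therefore \eqref{step} and \eqref{jump} extend \eqref{full} to all $t$. This proves \eqref{contr}.

By \eqref{linear}, the conditional expectation of the integrand in \eqref{sharp} is at most $C_\phi(\Ecal+1/\s)$. So \eqref{sharp} also follows from \eqref{full}. \qed

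\begin{remark}\label{rem-bit}
Suppose that at each time $t_j$ we also adjoin to $\Gs_j$ one random sign, determined by the past of the trajectory and by independent auxiliary randomness. This changes neither the chain nor $X$, and it adds at most $2\log2$ to \eqref{jump}. Hence \eqref{full} remains true for the enlarged fields.
\end{remark}

\section{Proof of Proposition \ref{prop-main}}

We first prove an inequality for deterministic profiles. We then show that it controls the entropy production of the chain.

\subsection{Expansion in the strength of the shock}\label{sec-exp}
We use the nonlinear Poincar\'e inequality of Kang--Vasseur \cite[Proposition 3.3]{KV21}, which is also the core of the contraction estimate in \cite{EEKO}.

\begin{proposition}[\cite{KV21}]\label{prop-KV}
For each $C_2>0$ there is $\delta_2>0$ such that the following holds. If $0<\delta<\delta_2$, $\int_0^1G^2\le C_2$ and $\Jcal\coloneqq\int_0^1y(1-y)G_y^2\,dy<\infty$, then
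\[
-\frac1\delta\Big(\int_0^1G^2+2\int_0^1G\Big)^2+(1+\delta)\int_0^1G^2+\frac23\int_0^1G^3+\delta\int_0^1|G|^3-(1-\delta)\Jcal\le0 .
\]
\end{proposition}

The quantity $\Jcal$ is the Dirichlet energy, for the normalized area, of $G$ viewed as a function of the height $1-2y$ on the unit sphere. So Ladyzhenskaya's inequality on the sphere gives
\begin{equation}\label{lady}
\int_0^1G^4\le C\|G\|^2\big(\|G\|^2+\Jcal\big).
\end{equation}

We split $W$ into a component along the shock family and a transversal one:
\[
g=\frac{s^2W^r-sW^p}{1+s^2},\qquad \Omega=W^p+\frac{W^r}s .
\]
Then $W=(g,-g/s)+O(|\Omega|)$, and $(1+s^{-2})g_\xi^2\le|W_\xi|^2$ by Cauchy--Schwarz.

\begin{lemma}\label{lem-contr}
There are positive constants $\beta,\iota,q_*,c_1,\e_0$ such that, for $\e<\e_0$ and all $W\in H^1_{loc}$ with $\|W\|<\infty$,
\begin{equation}\label{det}
\min_{|q|\le q_*}\big(qY(W)+2c_1\e q^2\big)+B(W)+3\beta\e\|W\|^2\le(1-4\beta)(1+s^{-2})\int g_\xi^2\,d\xi .
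\end{equation}
\end{lemma}

\begin{proof}
In this proof, $c$ and $C$ are independent of $\beta\in(0,1/4)$, $\iota$ and $\e$. We may assume that the right-hand side is finite.

\smallskip\noindent\emph{Step 1: large perturbations.}
By \eqref{rel},
\[
Y\le-c\lambda\|W\|^2+C\e\|W\|,\qquad B+3\beta\e\|W\|^2\le C\lambda\|W\|^2 .
\]
Since $\e=\iota\lambda$, there is $C_1$ such that $Y\le-\frac c2\lambda\|W\|^2$ when $\|W\|^2\ge C_1\iota^2$. We fix $q_*$ large and take $q=q_*$. The left-hand side of \eqref{det} is then at most
\[
-\lambda\|W\|^2+2c_1\e q_*^2\le\e(2c_1q_*^2-C_1\iota).
\]
This is negative if $c_1$ is small in terms of $\iota$.

From now on $\|W\|^2\le C_1\iota^2$. Put $G=g/\iota$, viewed as a function of $y$. Then $\|G\|^2\le C_2$ for a constant $C_2$ independent of $\iota$.

\smallskip\noindent\emph{Step 2: the bad term.}
We claim that for all $W\in\RR^2$,
\begin{align}
s\eta_\xi+W^rW^p&\ge c\,\Omega^2-\frac{s\gamma}3g^3-C(\e g^2+g^4),\label{pt1}\\
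-R_\xi&\le\frac\gamma2g^2+C\big(\e g^2+|g|^3+|\Omega||g|+\Omega^2\big).\label{pt2}
\end{align}
Since $R'(\ta)=s^{-2}+O(\e)$ and $R''(\ta)=-\gamma+O(\e)$, for small $W$ we have
\[
s\eta_\xi+W^rW^p=\frac s2\Omega^2-\frac{s\gamma}3(W^r)^3+O\big(\e(W^r)^2+(W^r)^4\big).
\]
With $W^r=g+O(|\Omega|)$ and Young's inequality, this gives \eqref{pt1} on a fixed ball $|W|\le\varrho$.

Outside that ball, we use $W^rW^p=s(W^r)^2-(s+s^{-1})gW^r$. If $|g|\le\varrho'|W|$ with $\varrho'$ small, the left-hand side of \eqref{pt1} is at least $c'|W|^2$. This is enough, because $\frac{s\gamma}3|g|^3\le g^2+Cg^4$. If $|g|>\varrho'|W|$, all the terms are bounded by a multiple of $g^4$. This proves \eqref{pt1}.

For \eqref{pt2}, replace $W$ by $(g,-g/s)$ using \eqref{rel}. Then expand in $g$ if $|g|\le1$, and use $|R_\xi|\le Cg^2$ otherwise.

We integrate \eqref{pt1} and \eqref{pt2}, and use $C\e\|\Omega\|\|g\|\le\frac c4\lambda\|\Omega\|^2+C'\e\iota\|g\|^2$ together with \eqref{lady}. For small $\iota$, the result is
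\begin{equation}\label{B-exp}
B+3\beta\e\|W\|^2\le-c\lambda\|\Omega\|^2+\frac{s\gamma\e\iota^2}2\Big[\big(1+C\beta+C\iota\big)\|G\|^2+\frac23\int_0^1G^3+C\iota\Jcal\Big].
\end{equation}
By \eqref{jacobian},
\begin{equation}\label{D-exp}
(1+s^{-2})\int g_\xi^2\,d\xi\ge\frac{s\gamma\e\iota^2}2(1-C\e)\Jcal .
\end{equation}

\smallskip\noindent\emph{Step 3: the shift term.}
In the same way, \eqref{rel} and \eqref{jacobian} give, for all $W$,
\begin{align*}
\eta_\xi&=s^{-2}g^2+O\big(\e g^2+|g|^3+|\Omega||g|+\Omega^2\big),\\
a\Zt'\cdot\Ucal_\xi&=-\e y'\big(2s^{-2}g+O(\lambda|g|+g^2+|\Omega|)\big).
\end{align*}
Therefore, with $\mathcal Y=\int_0^1G^2+2\int_0^1G$,
\[
Y=-\frac{\e\iota}{s^2}\Big[\mathcal Y+O\Big(\iota\|G\|+\iota\int_0^1|G|^3+\frac{\|\Omega\|}\iota\Big)\Big].
\]
By \eqref{lady}, $(\int|G|^3)^2\le\|G\|^2\int G^4\le C(\|G\|^2+\Jcal)$.

Take $q=-Y/(\e\sqrt\iota)$. We have $|Y|\le C\lambda\|W\|^2+C\e\|W\|\le C\e\iota$, so $|q|\le q_*$ for small $\iota$. If $c_1\le\sqrt\iota/4$, then
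\begin{equation}\label{Y-exp}
qY+2c_1\e q^2\le-\frac{Y^2}{2\e\sqrt\iota}\le\e\iota^2\Big[-\frac c{\sqrt\iota}\mathcal Y^2+C\iota\big(\|G\|^2+\Jcal\big)\Big]+C\sqrt\iota\,\lambda\|\Omega\|^2 .
\end{equation}
We combine \eqref{B-exp}, \eqref{D-exp} and \eqref{Y-exp}. For small $\iota$, the terms in $\Omega$ have a nonpositive sum. The difference of the two sides of \eqref{det}, divided by $s\gamma\e\iota^2/2$, is then at most
\[
-\frac c{\sqrt\iota}\mathcal Y^2+(1+C\beta+C\iota)\|G\|^2+\frac23\int_0^1G^3-(1-C\beta-C\iota)\Jcal .
\]
By Proposition \ref{prop-KV}, this is nonpositive once $\beta$ and $\iota$ are small. We then choose $c_1$ and $\e_0$.
\end{proof}

Since $y'\le C\e$, we may decrease $\e_0$ so that
\begin{equation}\label{small}
4\lambda^2\sup y'\le\beta^2\e .
\end{equation}
From now on $\e$ is fixed, and $c_0=c_1\e$.

\subsection{Truncation of the dissipation}
The thermal noise gives $\bar w$ an infinite Dirichlet integral on the whole line. We therefore need a version of Lemma \ref{lem-contr} with an integrable cutoff.

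\begin{lemma}\label{lem-trunc}
There is an integrable function $0\le\chi\le1$ such that, for $W$ as in Lemma \ref{lem-contr},
\[
\min_{|q|\le q_*}\big(qY(W)+c_0q^2\big)+B(W)+2\beta\e\|W\|^2\le(1-3\beta)\int\chi|W_\xi|^2\,d\xi .
\]
\end{lemma}

\begin{proof}
Let $\chi=\min(1,Ly(1-y))$ with $L$ large. Let $g^L$ equal $g$ on the interval $\{\chi=1\}$, and extend it continuously by constants. Set $W^L=W-(g-g^L)(1,-1/s)$. The $g$-component of $W^L$ is $g^L$.

Hardy's inequality states that $\int_0^bF^2\le4\int_0^by^2F_y^2$ if $F(b)=0$. We apply it near $y=0$ and near $y=1$. With \eqref{jacobian}, it gives
\[
\|W-W^L\|^2\le C\int_{\{\chi<1\}}y(1-y)\,g_\xi^2\,d\xi\le\frac CL\int\chi|W_\xi|^2\,d\xi .
\]
Apply Lemma \ref{lem-contr} to $W^L$, and let $q$ be the minimizer. The right-hand side of \eqref{det} is at most $(1-4\beta)\int\chi|W_\xi|^2$. By \eqref{YB-lip}, replacing $W^L$ by $W$ on the left-hand side costs at most
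\[
C\big(|q|+\|W\|+\|W-W^L\|\big)\|W-W^L\|\le\frac C{\sqrt L}\Big(q^2+\|W\|^2+\int\chi|W_\xi|^2\Big).
\]
For large $L$, this is at most $c_0q^2+\beta\e\|W\|^2+\beta\int\chi|W_\xi|^2$.
\end{proof}

\subsection{Local equilibrium}
In this subsection, $\mu$ is any law with $H+\Dcal<\infty$. We measure the distance of $\mu_i$ from a Gibbs measure by
\[
I_i=E\,H(\mu_i|\pi_{\Zt_i+M_i}),\qquad \varsigma_i=E[v_i|\Fs_{i+1}]-\Ucal_{\xi_i}(M_i).
\]
By \eqref{T2}, $E|\varsigma_i|^2\le CI_i$. The logarithm of $d\pi_{\Zt_i+M_i}/d\pi_{\Zt_i}$ is affine in $u_i$. Hence
\begin{equation}\label{e-dec}
e_i=E\,\eta_{\xi_i}(M_i)+I_i+E[M_i\cdot\varsigma_i]\le C(m_i^2+I_i).
\end{equation}

\begin{lemma}\label{lem-pred}
For $|j|\le10\s$,
\begin{equation}\label{pred-loc}
\sum_i\omega_iE|M_{i-j}-M_i|^2\le C\frac{|j|}\s(\Ecal+\Dcal),\qquad \sum_i\omega_iI_i\le\frac C\s(\Ecal+\Dcal).
\end{equation}
Moreover,
\begin{equation}\label{pred-glob}
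\sup_ie_i+\sum_iI_i\le C\Theta,\qquad\text{where }\ \Theta\coloneqq(H\Dcal/\s)^{1/2}+\Dcal/\s .
\end{equation}
\end{lemma}

\begin{proof}
Let $j\ge1$. The variable $M_i$ depends only on the sites to the right of $i$. So \eqref{def-d} and an approximation in $L^2$ give $E[M_i\cdot(w_{b+1}-w_b)]=E[M_i\cdot d_b]$ for $b\le i-1$. We also have $E[M_i\cdot M_{i-j}]=E[M_i\cdot w_{i-j}]$ and $m_i^2=E[M_i\cdot w_i]$. It follows that
\begin{equation}\label{key}
E|M_{i-j}-M_i|^2=m_{i-j}^2-m_i^2+2\sum_{b=i-j}^{i-1}E[M_i\cdot d_b].
\end{equation}
We multiply by $\omega_i$ and sum over $i$. By \eqref{omega}, the first two terms contribute at most $C(j/\s)\Ecal$. The last contributes at most $Cj\,\Ecal^{1/2}(\Dcal/\s^2)^{1/2}$. This proves the first bound in \eqref{pred-loc}. Negative $j$ are handled by shifting the index.

Next, for $\Fs_i$-measurable test functions $F$, \eqref{def-d} gives
\begin{equation}\label{score}
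E[\nabla_{u_i}F]=E\big[\big(w_i-M_{i-1}-E[d_{i-1}|\Fs_i]\big)F\big].
\end{equation}
We take for $F$ the product of a function of $u_i$ and a function of the later sites. This shows that $\mu_i$ has a density with logarithmic gradient $-w_i+M_{i-1}+E[d_{i-1}|\Fs_i]$. The logarithmic gradient of $\pi_{\Zt_i+M_i}$ is $-w_i+M_i$. By \eqref{LSI},
\begin{equation}\label{I-bound}
I_i\le C\,E\big(|M_{i-1}-M_i|^2+|d_{i-1}|^2\big).
\end{equation}
This gives the second bound in \eqref{pred-loc}.

Finally, we sum \eqref{key} with $j=1$ over $i\le i_0$. Since $\sum_im_i^2\le CH$, we get
\[
m_{i_0}^2+\sum_{i\le i_0}E|M_{i-1}-M_i|^2\le C(H\Dcal/\s)^{1/2}.
\]
With \eqref{I-bound} and \eqref{e-dec}, this proves \eqref{pred-glob}.
\end{proof}

For the rest of this section, $C$ is independent of $k$, while $C_k$ may depend on $k$. We assume that $\s$ is large in terms of $k$. Let $M(\xi)$ be the step function equal to $M_i$ on $[\xi_i,\xi_{i+1})$.

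\begin{lemma}\label{lem-block}
We have
\begin{align}
E\|\bar w-M\|^2+E\|\hat w-M\|^2&\le Ck(\Ecal+\Dcal)+C_k/\s,\label{block1}\\
E\int\chi|\bar w_\xi|^2\,d\xi&\le(1+C/\ell)\Dcal+C_k/\s .\label{block2}
\end{align}
\end{lemma}

\begin{proof}
Let $\xi\in[\xi_i,\xi_{i+1})$ and $x=X+\s\xi$. Then
\[
\bar w(\xi)-M_i=\sum_jK_\ell(x-j)(w_j-M_j)+\sum_jK_\ell(x-j)(M_j-M_i).
\]
By orthogonality, the first sum contributes at most $C(1+\Ecal)/\ell$ to \eqref{block1}. By Jensen's inequality and \eqref{pred-loc}, the second contributes at most $Ck(\Ecal+\Dcal)$.

For $\hat w$, it is enough to estimate $\bar v(\xi)-\Ucal_\xi(M_i)$. We write
\[
v_j-\Ucal_\xi(M_i)=\big(v_j-E[v_j|\Fs_{j+1}]\big)+\varsigma_j+\big(\Ucal_{\xi_j}(M_j)-\Ucal_\xi(M_i)\big).
\]
The first term is a martingale difference, and the second is controlled by $I_j$. The third is at most $C|M_j-M_i|+Ck|M_i|$ on the support of the kernel. This proves \eqref{block1}.

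For \eqref{block2}, put $\kappa_b(x)=\sum_{j>b}K_\ell'(x-j)$. It vanishes for $|x-b|>2\ell+1$, and it equals $K_\ell(x-b)+O(\ell^{-2})$ otherwise. We have $\bar w_\xi=\s\sum_b\kappa_b(w_{b+1}-w_b)$. We use the two components of $\bar w_\xi$ as test functions in \eqref{def-d}, and obtain
\[
E\Big[\bar w_\xi\cdot\s\sum_b\kappa_bd_b\Big]=E|\bar w_\xi|^2-\s^2\sum_jK_\ell'(x-j)^2\big(EV''(r_j)+1\big).
\]
Hence $E|\bar w_\xi|^2\le\s^2E|\sum_b\kappa_bd_b|^2+C\s^2/\ell^3$. Both $\sum_b|\kappa_b|$ and $\int|\kappa_b|\,dx$ are at most $1+C/\ell$. We conclude by Cauchy--Schwarz, after integration against $\chi\,d\xi=\chi\,dx/\s$.
\end{proof}

\subsection{Relative entropy method on half-lines}
We recall the entropy formula for a diffusion of finite energy (see \cite{Follmer}). Let $dx=b\,dt+\sqrt{2\mathsf a}\,dB$ in finite dimension, where $\mathsf a$ is a constant positive definite matrix and $b$ is adapted, with $E\int|b|^2dt<\infty$. Suppose that $x_0$ has finite entropy and finite second moment. Then $x_t$ has a density $\varrho_t$ whose Fisher information is integrable in time. Its entropy is absolutely continuous, and
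\[
\frac d{dt}\int\varrho\log\varrho=E\big[b\cdot\nabla\log\varrho-\nabla\log\varrho\cdot\mathsf a\nabla\log\varrho\big].
\]
Let $e^{-\Vcal(t,x)}$ be the density of a finite marginal of $\Pi_{X(t)}$, and let $\zeta=\nabla\log\varrho+\nabla\Vcal$. It\^o's formula for $\Vcal$ and an integration by parts then give
\begin{equation}\label{entropy-formula}
\frac d{dt}H(\varrho\,|\,e^{-\Vcal})=E\big[(b+\mathsf a\nabla\Vcal)\cdot\zeta-\zeta\cdot\mathsf a\zeta+\partial_t\Vcal\big].
\end{equation}

To stay in finite dimension, we first solve \eqref{chain} for $|i|\le n$ only, with the boundary values $z_{\pm(n+1)}=\Zt_{\pm(n+1)}(t)$. We extend its law at time $t$ to all of $\ZZ$ by giving the other sites the independent laws $\pi_{\Zt_i(t)}$. For this extended law $\mu^n_t$, we have $e_i=0$ and $M_i=0$ when $|i|>n$. Put
\[
S_i=\Big(\rho_i-\frac s\s\Ut'(\xi_i)\Big)\cdot EM_i+\frac{s+q}\s\,\Zt'(\xi_i)\cdot Ev_i .
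\]

\begin{lemma}\label{lem-prod}
For $\mu_t^n$ and almost every $t$, $\Dcal$ is finite and
\begin{equation}\label{prod}
\begin{aligned}
\frac{d\Hcal}{dt}\le{}&-(s+q)\lambda\sum_i\omega_ie_i-\sum_i(a_{i+1}-a_i)E[M_i^rM_i^p]+\sum_ia_iS_i\\
&+\beta\e\sum_i\omega_im_i^2-(1-\beta)\Dcal .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{entropy-formula} to the sites $j,\dots,n$. The matrix $\mathsf a$ is $-\s$ times the Dirichlet Laplacian, and $\nabla_{u_i}\Vcal=w_i$. Thus
\[
(b+\mathsf a\nabla\Vcal)_i=(\Acal w)_i+\rho_i-\frac s\s\Ut'(\xi_i)+\s w_{j-1}\mathbf 1_{\{i=j\}},
\]
where $w_{\pm(n+1)}$ is read as $0$. Since $E\zeta_i=Ew_i$, the deterministic part of this drift and the term $\partial_t\Vcal$ together give $\sum_{i\ge j}S_i$.

For $i,i'\in\{j,\dots,n\}$, integration by parts gives $E[\zeta_i^rw_{i'}^p]=E[w_i^rw_{i'}^p]$, and the same with $r$ and $p$ exchanged. So the Hamiltonian part telescopes:
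\[
\sum_{i=j}^nE[(\Acal w)_i\cdot\zeta_i]=-E[\zeta_j^pw_{j-1}^r]=-E[\zeta_j^pM_{j-1}^r].
\]
With the convention $\zeta_{n+1}=0$, we arrive at
\[
\frac{dH_j}{dt}=\sum_{i\ge j}S_i-E[\zeta_j^pM^r_{j-1}]+\s E[(M_{j-1}-\zeta_j)\cdot\zeta_j]-\s\sum_{i=j}^nE|\zeta_{i+1}-\zeta_i|^2 .
\]
For $j=-n$ we have $M_{j-1}=0$ and $d_i=\zeta_{i+1}-\zeta_i$, with $\zeta$ extended by zero. So $dH/dt=\sum_iS_i-\Dcal$.

For general $j$, \eqref{score} shows that $\zeta_j=M_{j-1}+E[d_{j-1}|\Fs_j]$. Dropping the negative squares, we get
\[
\frac{dH_{i+1}}{dt}\le\sum_{j>i}S_j-E[M_i^rM_i^p]+(\s+1)\,m_i\big(E|d_i|^2\big)^{1/2}.
\]
This also holds for $i\ge n$, where $H_{i+1}=0$ and the last two terms have a nonnegative sum, because $M_n=-Ed_n$. It holds for $i<-n$ as well, where $H_{i+1}=H$.

We insert these bounds into \eqref{def-H}, and use $\dot a_i=-(s+q)\lambda\omega_i$. For large $\s$ we have $0\le(a_{i+1}-a_i)(\s+1)\le4\lambda\s\omega_i$. By Young's inequality and \eqref{small},
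\[
4\lambda\s\sum_i\omega_im_i\big(E|d_i|^2\big)^{1/2}\le\beta\Dcal+\frac{4\lambda^2\sup y'}\beta\sum_i\omega_im_i^2\le\beta\Dcal+\beta\e\sum_i\omega_im_i^2 .
\]
This proves \eqref{prod}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-main}}
We call a term \emph{negligible} if its absolute value is at most
\[
C\sqrt k\,(\Ecal+\Dcal+q^2)+C_k/\s .
\]

\smallskip\noindent\emph{Step 1: reduction to the conditional means.}
In \eqref{prod}, we replace $e_i$ by $E\eta_{\xi_i}(M_i)$, $Ev_i$ by $E\,\Ucal_{\xi_i}(M_i)$, $a_{i+1}-a_i$ by $\lambda\omega_i$, and $\rho_i$ by $0$. By \eqref{e-dec}, the total error is at most
\[
C\sum_i\omega_i\Big(I_i+(1+m_i)\sqrt{I_i}+\frac{m_i+m_i^2}\s\Big).
\]
It is negligible by \eqref{pred-loc}. In particular, the term that is linear in $\sqrt{I_i}$ satisfies
\[
\sum_i\omega_i\sqrt{I_i}\le C\Big(\frac{\Ecal+\Dcal}\s\Big)^{1/2}\le C\sqrt k\,(\Ecal+\Dcal)+\frac C{\sqrt k\,\s}.
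\]
We have the identity $\Zt'\cdot\Ucal_\xi(W)-\Ut'\cdot W=-\e y'R_\xi(W)$. So the first line of \eqref{prod} becomes $\s^{-1}\sum_iE\,P(\xi_i,M_i)$, where $P(\xi,W)$ is the integrand of $qY(W)+B(W)$.

\smallskip\noindent\emph{Step 2: reduction to the block averages.}
By \eqref{rel} and \eqref{derivs}, for $\xi\in[\xi_i,\xi_{i+1})$,
\[
|P(\xi,\bar w)-P(\xi_i,M_i)|\le Cy'(\xi)\big(|q|+|\bar w|+|M_i|\big)\big(|\bar w-M_i|+|M_i|/\s\big).
\]
The expected integral of the right-hand side is negligible, by \eqref{block1} and $E\|M\|^2\le C\Ecal$. For the same reason, $\sum_i\omega_im_i^2-E\|\bar w\|^2$ is negligible. Thus, up to negligible terms,
\[
\frac{d\Hcal}{dt}\le E\big[qY(\bar w)+B(\bar w)+2\beta\e\|\bar w\|^2\big]-\beta\e\sum_i\omega_im_i^2-(1-\beta)\Dcal .
\]

\smallskip\noindent\emph{Step 3: contraction.}
We apply Lemma \ref{lem-trunc} to $\bar w$, for each configuration, and then use \eqref{block2}. Up to negligible terms, this gives
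\[
\frac{d\Hcal}{dt}\le E\,\Psi(q,Y(\bar w))-c_0q^2-\beta\e\sum_i\omega_im_i^2-\beta\Dcal .
\]
We have $|\qq(Y(W))|\le C\min(1,\|W\|)$. Hence \eqref{dPsi} and \eqref{YB-lip} give
\[
|\Psi(q,Y(\bar w))-\Psi(q,\hat Y)|\le C\big(|q|+\|\bar w\|+\|\hat w\|\big)\|\bar w-\hat w\|,
\]
and the expectation of this is negligible by \eqref{block1}. By \eqref{e-dec} and \eqref{pred-loc}, we also have $\Ecal\le C\sum_i\omega_im_i^2+C(\Ecal+\Dcal)/\s$.

We now fix $k$ small and then $\s_0$ large. We obtain
\[
\frac{d\Hcal}{dt}+c(\Ecal+\Dcal+q^2)\le E\,\Psi(q,\hat Y)+\frac C\s ,
\]
with constants independent of $n$. This is \eqref{main-est} for $\mu^n_t$.

\smallskip\noindent\emph{Step 4: the limit $n\to\infty$.}
We run the finite and the infinite chains with the same initial data and the same Brownian motions. The initial second moments are bounded uniformly in $i$, by \eqref{T2}. The drift is Lipschitz and couples only nearest neighbors. So the second moments stay bounded uniformly in $i$ and $n$ on bounded time intervals, and each $u_i^n(t)$ converges to $u_i(t)$ in $L^2$. Since the $\omega_i$ are summable, \eqref{YB-lip} shows that the integral of $E\Psi(q,\hat Y)$ converges.

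At $t=0$, each entropy in the second expression of \eqref{def-H} is no larger for $\mu_0^n$ than for $\mu_0$. On the left-hand side of \eqref{main-est}, we use the variational formulas
\begin{align*}
e_i&=\sup_FE\Big[F-\log\int e^F\,\pi_{\Zt_i}(du_i)\Big],\\
E|d_i|^2&=\sup_FE\big[2(w_{i+1}-w_i)\cdot F-2(\nabla_{u_{i+1}}-\nabla_{u_i})\cdot F-|F|^2\big].
\end{align*}
Here $F$ ranges over $C_b^1$ functions of finitely many sites. It is scalar and $\Fs_i$-measurable in the first formula, and $\RR^2$-valued in the second. Both quantities are therefore lower semicontinuous along $\mu_t^n\to\mu_t$. Fatou's lemma gives \eqref{main-est} for the infinite chain. \qed

\section{Proof of Theorem \ref{thm-clt}: Fluctuations}

In this section, constants may depend on $T$, $f$ and $\theta$. We assume $\s_0\le\s\le N$, and we put $\nu=\s/N$ and $q=\dot X-s$.

\subsection{The dual problem}\label{sec-dual}
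On each side of the shock, we expand $\psi$ in the basis $l(c),l(-c)$, where $c=c_\pm$. The equations in \eqref{dual} say that the coefficient of $l(\pm c)$ is constant along lines of velocity $\pm c$.

On the left, every line of velocity $-c_-$ reaches $t=T$. So the coefficient of $l(-c_-)$ is determined by $f$, up to and including the shock. We have
\[
J\cdot l(c)=\e(c+s)/s^2,
\]
which is nonzero for $c=c_-$. Hence the condition $J\cdot\psi(t,st)=\Lambda(t)$ determines the whole trace $\psi(t,st)$. The other three coefficients are then transported backward, either from this trace or from $f$.

The trace is smooth and equals $f(sT)$ at $t=T$. Thus $\psi$ is Lipschitz, piecewise smooth and compactly supported. Moreover, $\psi_x(t,\cdot)$ has bounded variation, uniformly in $t$.

Let $\psi^\nu(t,\cdot)$ be the convolution of $x\mapsto\psi(t,x+st)$ with a standard mollifier supported in $[-\nu,\nu]$. We attach this test function to the shift, by setting
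\[
\psi_i(t)=\psi^\nu\Big(\frac tN,\frac{i-X(t)}N\Big),\qquad0\le t\le NT .
\]
It is supported on at most $CN$ sites, and it is $\Gs_j$-measurable for $t\in(t_j,t_{j+1}]$.

\subsection{Replacement of the nonlinear current}
Let $\tilde c_i^{\,2}=1/R'(\ta(\xi_i))$. The nonlinear part of the tension, and its contribution to the tested equation, are
\[
\Upsilon_i=w_i^r-\tilde c_i^{\,2}v_i^r,\qquad Q(t)=\sum_i(\psi^p_{i+1}-\psi_i^p)\,\Upsilon_i .
\]
We must show that the time integral of $Q$ is $o(\sqrt N)$. This is the Boltzmann--Gibbs principle. At a fixed time $Q$ has size $N^{-1/2}$, so some cancellation in time is needed. We obtain it from Remark \ref{rem-bit}.

Let $F(x)=\sqrt{x^2+\s}$ and $L_j=\int_0^{t_j\wedge NT}Q\,dt$. Using independent uniform variables, choose signs $\epsilon_j\in\{-1,1\}$ whose conditional mean, given the whole trajectory, is $F'(L_j)$. From now on $\Gs_j$ also contains $\epsilon_0,\dots,\epsilon_j$, and all conditional quantities refer to these fields. By \eqref{full} and Remark \ref{rem-bit},
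\begin{equation}\label{apriori}
\sup_{t\le NT}\EE H(t)+\EE\int_0^{NT}(\Dcal+q^2)\,dt\le C\frac N\s .
\end{equation}
By H\"older's inequality, it follows that
\begin{equation}\label{apriori2}
\EE\Big(\int_0^{NT}|q|\,dt\Big)^2\le C\frac{N^2}\s,\qquad
\EE\int_0^{NT}\sqrt\Theta\,dt\le C\frac{N^{5/4}}{\s^{3/4}} .
\end{equation}

\begin{lemma}\label{lem-BG}
We have $\EE\big|\int_0^{NT}Q\,dt\big|\le C(\sqrt\s+N/\s)$.
\end{lemma}

\begin{proof}
We split $Q=Q'+Q''$, where $Q''$ is obtained by replacing $\Upsilon_i$ with
\[
E[\Upsilon_i|\Fs_{i+1}]=-\tilde c_i^{\,2}\big(R_{\xi_i}(M_i)+\varsigma_i^r\big).
\]
The coefficients in $Q$ are $O(1/N)$. By \eqref{pred-glob}, $E|Q''|\le C(H/N+\sqrt{\Theta/N})$. Hence \eqref{apriori} and \eqref{apriori2} give
\[
\EE\int_0^{NT}|Q''|\,dt\le C\frac N\s+C\Big(\frac N\s\Big)^{3/4}\le C\frac N\s .
\]
The part $Q'$ is a sum of martingale differences in $i$. So $EQ'=0$ and $E|Q'|^2\le C(N+H)/N^2$, which gives $\EE|Q'|^2\le C/N$.

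Let $\alpha_j'$ and $\alpha''_j$ be the integrals of $Q'$ and $Q''$ over $(t_j,t_{j+1}]\cap[0,NT]$. Since $|F'|\le1$ and $|F''|\le\s^{-1/2}$,
\[
F(L_{j+1})\le F(L_j)+F'(L_j)(L_{j+1}-L_j)+\frac{|\alpha_j'|^2}{2\sqrt\s}+2|\alpha_j''| .
\]
The increment $L_{j+1}-L_j$ depends only on the trajectory. The sign $\epsilon_j$ is $\Gs_j$-measurable, and $\EE[\alpha_j'|\Gs_j]=0$. Therefore
\[
\EE\big[F'(L_j)(L_{j+1}-L_j)\big]=\EE\big[\epsilon_j(\alpha_j'+\alpha_j'')\big]\le\EE|\alpha_j''| .
\]
Finally, $\sum_j\EE|\alpha_j'|^2\le h\,\EE\int_0^{NT}|Q'|^2dt\le C\s$. Summing over $j$ proves the lemma.
\end{proof}

\subsection{Proof of the estimate \eqref{clt-est}}
We call a random variable \emph{small} if its expected absolute value is at most $C((N\s)^{1/4}+N/\s)$. Note that $\sqrt\s\le(N\s)^{1/4}$.

By \eqref{eq-v} and summation by parts,
\begin{equation}\label{Ito}
\begin{aligned}
d\sum_i\psi_i\cdot v_i={}&\Big(\frac q\s\sum_i\psi_i\cdot\Ut'(\xi_i)+\sum_i\psi_i\cdot\rho_i-Q\Big)dt
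+\sqrt{2\s}\sum_i(\psi_{i+1}-\psi_i)\cdot dB_i\\
&+\sum_i\Big(b_i\cdot v_i+\s\Delta\psi_i\cdot w_i-\frac qN\psi^\nu_x\cdot v_i\Big)dt ,
\end{aligned}
\end{equation}
where
\[
b_i=\frac1N(\psi_t^\nu-s\psi_x^\nu)-\big(\tilde c_i^{\,2}(\psi^p_{i+1}-\psi^p_i),\ \psi^r_i-\psi^r_{i-1}\big),
\]
and the derivatives of $\psi^\nu$ are evaluated at $(t/N,(i-X)/N)$. We integrate \eqref{Ito} over $[0,NT]$.

\smallskip\noindent\emph{Step 1: the error terms.}
The stochastic integral has variance at most $C\s$. We also have $\sum_i|\rho_i|\le C/\s$. So these two terms are small. The term $Q$ is small by Lemma \ref{lem-BG}.

For $\pm x>\nu$, we have the exact identity $\psi^\nu_t-s\psi^\nu_x=(c_\pm^2\psi^{\nu,p}_x,\psi^{\nu,r}_x)$. By the exponential decay of the profile, $\sum_{\pm(i-X)>0}|\tilde c_i^{\,2}-c_\pm^2|\le C\s$. Also, $\psi^\nu_{xx}$ is bounded in $L^1$, and it is bounded by $C/\nu$ in $L^\infty$. Consequently,
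\[
|b_i|+\s|\Delta\psi_i|\le\frac CN,\qquad \sum_i\big(|b_i|+\s|\Delta\psi_i|\big)\le\frac{C\s}N .
\]
By \eqref{linear}, \eqref{pred-glob} and \eqref{apriori2}, the terms with these coefficients contribute at most
\[
C\,\EE\int_0^{NT}\Big(\frac{\sqrt\s}N+\frac\s N\sqrt\Theta\Big)dt\le C\sqrt\s+C(N\s)^{1/4}.
\]
By \eqref{linear} and \eqref{apriori}, the last term of \eqref{Ito} contributes at most
\[
\frac C{\sqrt N}\,\EE\int_0^{NT}|q|\,(1+\sqrt H)\,dt\le C\frac N\s .
\]

\smallskip\noindent\emph{Step 2: the shift term.}
Since $\psi$ is Lipschitz and $\int\Ut'=-J$,
\[
\frac1\s\sum_i\psi_i\cdot\Ut'(\xi_i)=-\Lambda(t/N)+O(\nu+1/\s).
\]
After multiplication by $q$ and integration, the remainder is small by \eqref{apriori2}. We integrate the main term by parts in time. Up to small terms, we obtain
\begin{equation}\label{almost}
\sum_i\psi_i(NT)\cdot v_i(NT)+\sqrt N\,J\cdot f(sT)\,\Xcal^N(T)+\sqrt N\int_0^T\theta\,\Xcal^Ndt=\sum_i\psi_i(0)\cdot v_i(0).
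\end{equation}

\smallskip\noindent\emph{Step 3: the initial and final times.}
Let $\Xi=X(NT)-sNT$. By \eqref{apriori2}, $\EE\,\Xi^2\le CN^2/\s$. We have $|\psi_i(NT)-f(i/N)|\le C(\nu+|\Xi|/N)$. By \eqref{linear}, replacing $\psi_i(NT)$ with $f(i/N)$ in \eqref{almost} costs at most
\[
C\sqrt N\,\EE\Big[\Big(\nu+\frac{|\Xi|}N\Big)\big(1+\sqrt{H(NT)}\big)\Big]\le C\Big(\sqrt\s+\frac N\s\Big).
\]
In the same way, the right-hand side of \eqref{almost} equals $\sqrt N\,\Phi^N_0(\psi(0,\cdot))$ up to a small term.

Finally, we differentiate with respect to the position of the profile, and find
\[
\sum_if\Big(\frac iN\Big)\cdot\Big(\Ut\Big(\frac{i-X(NT)}\s\Big)-\Ut\Big(\frac{i-sNT}\s\Big)\Big)
=\Xi\,\Big(J\cdot f(sT)+O\Big(\nu+\frac1\s+\frac{|\Xi|}N\Big)\Big).
\]
The remainder is again small. So the first two terms of \eqref{almost} add up to $\sqrt N\,\Phi_T^N(f)$, up to small terms. Dividing by $\sqrt N$ gives \eqref{clt-est}.

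\subsection{Identification of the limit}
Assume \eqref{regime}. Under $\Pi_0$, the $v_i$ are independent and centered, with bounded fourth moments. Their covariance is $\operatorname{diag}(\tilde c_i^{\,-2},1)$, and $\s/N\to0$. By the Lindeberg theorem, $\Phi_0^N$ converges to $\Phi_0$, jointly on compactly supported Lipschitz test functions. In view of \eqref{clt-est}, it remains to compute $\Phi_0(\psi(0,\cdot))$.

The construction of Section \ref{sec-dual} is linear in $(f,\Lambda)$, and it makes sense for square integrable data. Let $\mathsf S_Tf$ be the value at $t=0$ of the solution with data $(f,0)$. It is a finite sum of affinely rescaled pieces of $f$, so $\mathsf S_T$ is bounded on $L^2$. We define
\begin{equation}\label{reg}
\Phi_T^{reg}(f)=\Phi_0(\mathsf S_Tf).
\end{equation}
For the data $(0,\mathbf 1_{[0,t]})$, the trace on the shock is $l(c_-)/(J\cdot l(c_-))$ up to time $t$, and zero afterwards. On the right of the shock we decompose it by
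\begin{equation}\label{basis}
l(c)=\frac{c_++c}{2c_+}\,l(c_+)+\frac{c_+-c}{2c_+}\,l(-c_+).
\end{equation}
A line of velocity $c$ that meets the shock at time $t'$ starts from $x=(s-c)t'$. So the value of this solution at time $0$ is $\Gamma_t$.

Since $\Lambda=J\cdot f(sT)\,\mathbf 1_{[0,T]}+\int_0^T\theta(t)\mathbf 1_{[0,t]}\,dt$, we conclude that
\[
\Phi_0(\psi(0,\cdot))=\Phi^{reg}_T(f)+J\cdot f(sT)\,\Xcal(T)+\int_0^T\theta\,\Xcal\,dt .
\]
For the covariance $\operatorname{diag}(c^{-2},1)$, the vectors $l(c)$ and $l(-c)$ are orthogonal, and each has squared length $2$. Hence the three terms of $\Gamma_t$ give independent Brownian motions. Their variances add up to $\mathsf Dt$, with $\mathsf D$ as in \eqref{diffusion}. This completes the proof of Theorem \ref{thm-clt}. \qed

\smallskip
We end by verifying \eqref{wake}. For $f=\phi\,l(-c_-)$ supported in the wake, and $\Lambda=0$, the trace is
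\[
\phi\big(st-c_-(T-t)\big)\Big(l(-c_-)+\frac{c_--s}{c_-+s}\,l(c_-)\Big)=\phi\big(st-c_-(T-t)\big)\,\frac{2c_-}{c_-+s}\,l(-s).
\]
We use the first expression on the left of the shock, and the second one with \eqref{basis} on the right. An incoming family with velocity $c$ and coefficient $\alpha$ contributes $2\alpha^2|s-c|\,\|\phi\|_{L^2}^2/(c_-+s)$ to the variance. The sum over the three families gives the left-hand side of \eqref{wake}. Its expansion follows from $s=(c_-+c_+)/2+O(\e^2)$.

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{EO} N. Braxmeier-Even and S. Olla, Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise, \emph{Arch. Ration. Mech. Anal.} 213 (2014).

\bibitem{BM} A. Bressan and A. Marson, A variational calculus for discontinuous solutions of systems of conservation laws, \emph{Comm. Partial Differential Equations} 20 (1995).

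\bibitem{CY} C.-C. Chang and H.-T. Yau, Fluctuations of one dimensional Ginzburg--Landau models in nonequilibrium, \emph{Comm. Math. Phys.} 145 (1992).

\bibitem{CKV} G. Chen, M.-J. Kang and A. F. Vasseur, From Navier--Stokes to BV solutions of the barotropic Euler equations, arXiv:2401.09305.

\bibitem{CKK} M. Choe, M.-J. Kang and C. Kim, Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks, arXiv:2605.24392.

\bibitem{EEKO} S. Eo, N. Eun, M.-J. Kang and H. Oh, Stability of Riemann shocks for isothermal Euler by inviscid limits of global-in-time large Navier--Stokes flows, arXiv preprint, May 2025.

\bibitem{FF} P. A. Ferrari and L. R. G. Fontes, Shock fluctuations in the asymmetric simple exclusion process, \emph{Probab. Theory Related Fields} 99 (1994).

\bibitem{FKS} P. A. Ferrari, C. Kipnis and E. Saada, Microscopic structure of travelling waves in the asymmetric simple exclusion process, \emph{Ann. Probab.} 19 (1991).

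\bibitem{Follmer} H. F\"ollmer, Time reversal on Wiener space, in \emph{Stochastic processes---mathematics and physics}, Lecture Notes in Math. 1158, Springer, 1986.

\bibitem{Fritz90} J. Fritz, On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolaou--Varadhan, \emph{Comm. Math. Phys.} 133 (1990).

\bibitem{Fritz11} J. Fritz, Microscopic theory of isothermal elastodynamics, \emph{Arch. Ration. Mech. Anal.} 201 (2011).

\bibitem{FT} J. Fritz and B. T\'oth, Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas, \emph{Comm. Math. Phys.} 249 (2004).

\bibitem{JM} M. Jara and O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

\bibitem{KV21} M.-J. Kang and A. F. Vasseur, Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system, \emph{J. Eur. Math. Soc.} 23 (2021).

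\bibitem{KVInv} M.-J. Kang and A. F. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems, \emph{Invent. Math.} 224 (2021).

\bibitem{KVW} M.-J. Kang, A. F. Vasseur and Y. Wang, Time-asymptotic stability of composite waves of viscous shock and rarefaction for barotropic Navier--Stokes equations, \emph{Adv. Math.} 419 (2023).

\bibitem{MO18} S. Marchesani and S. Olla, Hydrodynamic limit for an anharmonic chain under boundary tension, \emph{Nonlinearity} 31 (2018).

\bibitem{MO19} S. Marchesani and S. Olla, Hydrodynamic limits and Clausius inequality for isothermal non-linear elastodynamics with boundary tension, arXiv:1911.13167.

\bibitem{MS} C. B. Mendl and H. Spohn, Shocks, rarefaction waves, and current fluctuations for anharmonic chains, \emph{J. Stat. Phys.} 166 (2017).

\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993).

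\bibitem{OX} S. Olla and L. Xu, Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit, \emph{Nonlinearity} 33 (2020).

\bibitem{RS} A. R\'akos and G. M. Sch\"utz, Exact shock measures and steady-state selection in a driven diffusive system with two conserved densities, \emph{J. Stat. Phys.} 117 (2004).

\bibitem{Rez} F. Rezakhanlou, A central limit theorem for the asymmetric simple exclusion process, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38 (2002).

\bibitem{Sep} T. Sepp\"al\"ainen, Diffusive fluctuations for one-dimensional totally asymmetric interacting random dynamics, \emph{Comm. Math. Phys.} 229 (2002).

\bibitem{Spohn} H. Spohn, \emph{Large scale dynamics of interacting particles}, Springer, 1991.

\bibitem{Var} S. R. S. Varadhan, Large deviations for the asymmetric simple exclusion process, \emph{Adv. Stud. Pure Math.} 39 (2004).

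\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991).

\end{thebibliography}
\end{document}
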